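\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[2]{\left\langle #1\right\rangle_{#2}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\title{Horocycle flows at primes and at products of $k$ primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every horocycle orbit on $SL(2,\R)/\Gamma$ equidistributes along the primes, for all co-compact lattices $\Gamma$ outside a subset of Teichm\"uller space of Hausdorff dimension zero. For an arbitrary lattice, arithmetic or not, we prove that every non-periodic orbit equidistributes along the integers with exactly $k$ prime factors, for each $k\geq2$, and that the non-periodic points whose prime orbit is not dense lie on at most countably many horocycles.
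\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
By theorems of Bourgain \cite{Bo} and Wierdl \cite{Wi}, the averages
$$
\frac1{\pi(N)}\sum_{p\leq N}f(T^px)
$$
converge almost everywhere if $T$ preserves a probability measure and $f\in L^r$, $r>1$. Here and below $p$ and $q$ denote primes. When $T$ and $f$ are continuous one can ask for convergence at every point. Such a statement is called a prime number theorem (PNT) for $T$, and it is a harder companion of Sarnak's M\"obius orthogonality conjecture. The usual approach needs good bounds for the type I sums $\sum_nf(T^{mn}x)$ and the type II sums $\sum_nf(T^{m_1n}x)\overline{f(T^{m_2n}x)}$, with moduli up to $N^{1/2}$ and $N^{1/3}$ respectively \cite{DFI}. It has succeeded for few systems, notably circle rotations (Vinogradov) and nilsystems \cite{GT}.

We consider the horocycle flow $(h_t)$ on $X=SL(2,\R)/\Gamma$, where $\Gamma$ is a lattice. Every non-periodic orbit equidistributes for the Haar probability measure $\mu$ \cite{Fu,DS}, and a conjecture of Margulis and Shah predicts that
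\begin{equation}\label{PNT}
\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\leq N}f(h_px)=\int_Xf\,d\mu\qquad\text{for all }f\in C_c(X)
\end{equation}
at every non-periodic point. To our knowledge this has not been proved for any lattice. Venkatesh \cite{Ve} treated the times $n^{1+\delta}$, and Katz \cite{Ka} showed that the exceptional set for polynomial times does not have full dimension. Bourgain, Sarnak and Ziegler \cite{BSZ} deduced M\"obius orthogonality, without a rate, from Ratner's classification of joinings \cite{Ra1}. Sarnak and Ubis \cite{SU}, and later Streck \cite{Sk}, showed that prime orbits cannot be very concentrated. McAdam \cite{Mc} obtained density along integers with boundedly many prime factors. For non-compact $X$, Kanigowski and Radziwi\l\l{} \cite{KR} proved that non-periodic prime orbits are dense under the Hardy--Littlewood conjecture.

The closest result to ours is due to Forni, Kanigowski and Radziwi\l\l{} \cite{FKR}. They proved equidistribution along products of two primes when $\Gamma$ is co-compact and arithmetic or $\Gamma=SL(2,\mathbb Z)$. Their type II estimates come from the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW} (see also \cite{LMY}), whose closing lemma uses arithmeticity.

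Our first result proves the conjecture for almost all compact surfaces. For a co-compact lattice $\Gamma_0$, let $\mathcal T(\Gamma_0)$ be the Teichm\"uller space of conjugacy classes of embeddings of $\Gamma_0$ in $SL(2,\R)$ as a co-compact lattice. It is a smooth manifold, of dimension $6g-6$ for a surface group of genus $g$.

\begin{theorem}\label{thm:A}
There is a set $\cE\subset\mathcal T(\Gamma_0)$ of Hausdorff dimension zero such that, for every lattice $\Gamma$ in $\mathcal T(\Gamma_0)\setminus\cE$, the limit \eqref{PNT} holds at every point $x\in X$, uniformly in $x$.
\end{theorem}

The second result extends the theorems of \cite{FKR} to all lattices and to any number $k\geq 2$ of prime factors, and gives a rate. Let $\Omega(n)$ be the number of prime factors of $n$, with multiplicity, and let $\pi_k(N)=\#\{n\leq N:\Omega(n)=k\}$.

\begin{theorem}\label{thm:B}
Let $\Gamma$ be any lattice and let $k\geq2$. For every non-periodic $x\in X$ and every $f\in C_c(X)$,
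$$
\lim_{N\to\infty}\frac1{\pi_k(N)}\sum_{n\leq N,\ \Omega(n)=k}f(h_nx)=\int_Xf\,d\mu .
$$
If $\Gamma$ is co-compact and $f$ is smooth, the error is $O_{\Gamma,f,k}(1/\log\log N)$, uniformly in $x$.
\end{theorem}

At periodic points the question reduces to a classical one about circle rotations. The third result concerns the primes for a prescribed lattice, such as $SL(2,\mathbb Z)$.

\begin{theorem}\label{thm:C}
Let $\Gamma$ be any lattice.
\begin{enumerate}
\item[(a)] The non-periodic points at which \eqref{PNT} fails form a set of Hausdorff dimension at most $1$.
\item[(b)] For every non-empty open $O\subset X$, the non-periodic points $x$ such that $\{h_px\}_p$ misses $O$ lie on finitely many horocycles. Hence $\{h_px\}_p$ is dense for all non-periodic $x$ outside a countable union of horocycles.
\end{enumerate}
\end{theorem}

The set in (a) is a union of horocycles, so any smaller bound would mean that it is empty. We do not prove that it is empty for every lattice, and the full conjecture remains open. In particular, Theorem \ref{thm:A} exhibits no specific lattice, is vacuous for rigid lattices, and does not cover non-uniform ones.

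\subsection{Outline of the proof and new methods}
The main tool is a large sieve inequality (Theorem \ref{thm:LS}). It says that a bounded function on $[0,T]$ can correlate with only $T^\eps$ essentially different horocycle segments of length $T$. Two nearby segments drift apart in the direction of the flow, as in Ratner's work \cite{Ra1}. Mixing and equidistribution, combined as in \cite{Ve}, then make them almost orthogonal. So the segments correlating with a given function occur in small, widely separated clusters. Distinct clusters remain distinct on a subinterval of length $T^{1-\gamma}$, and the count follows by induction on the length. No closing lemma, projection theorem or classification of joinings is needed.

The argument still works when the two segments lie on different surfaces. The drift is then a function of Weierstrass type instead of a polynomial, and we show in the appendix that it is rarely small. Applied to the indicator function of the primes, the large sieve confines the bad lattices at time $N$ to $N^\eps$ balls of radius $1/N$. This gives Theorem \ref{thm:A}.

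For a fixed lattice, the large sieve yields a power saving in twisted integrals along any pair of orbits, so that sums can be replaced by integrals. Together with the linearization method of Dani and Margulis \cite{DM}, this gives type II estimates on average for moduli up to $N^\delta$. These estimates lose their strength when the orbit stays near a short closed horocycle. There we follow the plan of \cite{FKR}, which builds on \cite{SU}: minor arcs are treated by the methods of van der Corput and Vinogradov, and major arcs by Gallagher's theorem and a bound for character twists.

\section{A large sieve inequality for horocycle orbits}
\subsection{Notation and classical estimates}
Let $G=SL(2,\R)$, with Lie algebra $\mathfrak g$, and let
$$
h_t=\exp(tU)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad\text{so that}\quad a_sh_t=h_{e^st}a_s .
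$$
We write $e(\theta)=e^{2\pi i\theta}$ and $\av{\Psi}{T}=\frac1T\int_0^T\Psi(t)\,dt$. In this section $(\cX,d)$ is one of the following $G$-spaces.

\smallskip
\noindent{\bf (I)} $\cX=X=G/\Gamma$ for an arbitrary lattice, with the metric induced by a right-invariant Riemannian metric on $G$. We regard $X$ as a single fibre.

\smallskip
\noindent{\bf (II)} $\cW\subset\R^n$ is a closed ball, and $\rho_\omega:\Gamma_0\to G$, $\omega\in\cW$, is a smooth family of embeddings with discrete co-compact image. We assume that there are no $\omega\in\cW$, $v\in\R^n\setminus\{0\}$ and $Y\in\mathfrak g$ with
\begin{equation}\label{cob}
\partial_v\rho_\omega(\gamma)=\rho_\omega(\gamma)Y-Y\rho_\omega(\gamma)\qquad\text{for all }\gamma\in\Gamma_0 .
\end{equation}
We put $\cX=(G\times\cW)/\Gamma_0$, where $(g,\omega)\gamma=(g\rho_\omega(\gamma),\omega)$. This compact manifold fibres over $\cW$ with fibres $G/\rho_\omega(\Gamma_0)$. It is diffeomorphic over $\cW$ to a product \cite{We1}, and we give it a product metric.

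\smallskip
A \emph{test function} is a smooth $f:\cX\to[-1,1]$ with bounded derivatives of all orders and mean zero on each fibre. The positive constants $c,C$ may change from line to line. Constants may depend on $\cX$ and on the test functions, but exponents depend only on $\cX$.

If $\cX$ is compact put $\hgt\equiv1$. Otherwise choose a point $w_i$ on each of the finitely many closed horocycles of period $1$, and put
$$
V(x)=\{g\tbinom10:\ gw_i=x\text{ for some }i\},\qquad \hgt(x)=\max\Big(1,\max_{v\in V(x)}|v|^{-2}\Big).
$$
By the thick--thin decomposition, $V(x)$ is discrete, non-parallel vectors in $V(x)$ span an area at least $c$, and the injectivity radius at $x$ is $\gg1/\hgt(x)$. For $T\geq1$ put
$$
\hgt_T(z)=\hgt(a_{-\log T}z),\qquad P_T(z)=\frac T{\hgt_T(z)}=\min\Big(T,\min_{v\in V(z)}(v_1^2+T^2v_2^2)\Big).
$$
Thus $P_T=T$ in the compact case. As $T\to\infty$, $P_T(z)$ tends to infinity if $z$ is not periodic, and is eventually equal to the period otherwise. The formula also shows that
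\begin{equation}\label{Psub}
P_B(h_tz)\gg(B/T)^2P_T(z)\qquad(0\leq t\leq T,\ 1\leq B\leq T).
\end{equation}

We use three classical estimates: polynomial mixing \cite{Ra2}, effective equidistribution \cite{FF,St} (see also \cite{KM}), and quantitative non-divergence \cite{DM}. There are $\kappa_0\in(0,1)$ and $n_0\geq 1$ such that, for test functions $f$ and smooth $\varphi$,
\begin{gather}
\int f\cdot f\circ h_t\,d\mu\ll(1+|t|)^{-\kappa_0},\label{mix}\\
\av{\varphi(h_tz)}{T}=\int\varphi\,d\mu+O\big(\|\varphi\|_{C^{n_0}}P_T(z)^{-\kappa_0}\big),\label{equi}\\
\big|\{t\in[0,T]:\hgt_B(h_tz)>Y\}\big|\ll Y^{-1/2}T\qquad(1\leq B\leq P_T(z),\ Y\geq1).\label{nondiv}
\end{gather}
The integrals are over the relevant fibre. In case (II) the constants are uniform in $\omega$, since the spectral gap and the injectivity radius of the fibres are bounded below.

\begin{lemma}\label{lem:win}
Let $|\Psi|\leq1$, $|\av{\Psi}{T}|\geq1/Q$, $z\in\cX$ and $1\leq B\leq\min(P_T(z),T/4Q)$. Then the set of $t\in[0,T]$ with
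$$
|\av{\Psi(t+\cdot)}{B}|\geq1/4Q\qquad\text{and}\qquad\hgt_B(h_tz)\leq CQ^2
$$
has measure at least $T/8Q$.
\end{lemma}
\begin{proof}
The mean of $\av{\Psi(t+\cdot)}{B}$ over $t\in[0,T]$ differs from $\av\Psi T$ by at most $2B/T$. So the first condition holds on a set of measure at least $T/4Q$. Now use \eqref{nondiv}.
\end{proof}

\subsection{Divergence along the direction of the flow}
We compare segments of length $T$ using the metric
$$
d_T(z,z')=T\,d(a_{-\log T}z,a_{-\log T}z').
$$
Since $a_{-\log T}=h_{-t/T}a_{-\log(T/B)}\cdot a_{-\log B}h_t$, we have
\begin{equation}\label{lip}
d_T(z,z')\ll(T/B)^C\,d_B(h_tz,h_tz')\qquad(0\leq t\leq T,\ 1\leq B\leq T).
\end{equation}

In case (I) put $|g|_T=\max(|g_{12}|,\,T|g_{11}-1|,\,T|g_{22}-1|,\,T^2|g_{21}|)$. Conjugating by $a_{\log T}$ gives the following facts. If $|g|_T\leq cT$, then $d_T(z,gz)\ll|g|_T$. If $d_T(z,z')\leq cT$, then $z'=gz$ with $|g|_T\asymp d_T(z,z')$. Finally, there is at most one $g$ with $z'=gz$ and $|g|_T\leq cT/\hgt_T(z)$. We also have
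\begin{equation}\label{conj}
h_tgh_{-t}=\begin{pmatrix}g_{11}+g_{21}t&\sigma_g(t)\\g_{21}&g_{22}-g_{21}t\end{pmatrix},\qquad\sigma_g(t)=g_{12}+(g_{22}-g_{11})t-g_{21}t^2 .
\end{equation}
The identity $g_{11}^2-1=g_{12}g_{21}-g_{11}(g_{22}-g_{11})$ shows that
\begin{equation}\label{size}
|g|_T\asymp\max_{[0,T]}|\sigma_g|\qquad\text{if }|g_{11}-1|\leq\tfrac12\text{ and }\max_{[0,T]}|\sigma_g|\leq T .
\end{equation}

\begin{proposition}\label{prop:drift}
There is $\alpha\in(0,1)$ with the following property. If $T\geq C$ and $0<\Delta=d_T(z,z')\leq T^{1/2}$, then there is $\sigma:[0,T]\to\R$ such that
\begin{enumerate}
\item[(a)] $d(h_tz',h_{t+\sigma(t)}z)\ll(1+\Delta)^2T^{-\alpha}$;
\item[(b)] $|\sigma(t)|\ll\Delta$ and $|\sigma(t)-\sigma(t')|\ll\Delta(|t-t'|/T)^\alpha$;
\item[(c)] $|\{t:|\sigma(t)|\leq\eps\Delta\}|\ll\eps^\alpha T$ for all $\eps>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
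In case (I) write $z'=gz$ with $|g|_T\asymp\Delta$, and take $\sigma=\sigma_g$. By \eqref{conj}, $h_tgh_{-t-\sigma(t)}=I+O((1+\Delta)^2/T)$, which gives (a). Parts (b) and (c) hold with $\alpha=1/2$, because $\sigma$ is a polynomial of degree at most two with maximum $\asymp\Delta$. Case (II) is proved in Section \ref{sec:app}.
\end{proof}

\subsection{The large sieve}
Fix a test function $f$. For $u=(z,\theta)$ and $u'=(z',\theta')$ in $\cX\times[0,1]$ put
$$
\Phi_u(t)=f(h_tz)e(\theta t),\qquad D_T(u,u')=\max\big(d_T(z,z'),\,T|\theta-\theta'|\big).
$$

\begin{lemma}\label{lem:orth}
There is $\alpha_1>0$ such that, if $1\leq D=D_T(u,u')\leq T^{\alpha_1}$ and $\hgt_T(z)\leq T^{\alpha_1}$, then $\av{\Phi_u\overline{\Phi_{u'}}}{T}\ll D^{-\alpha_1}$.
\end{lemma}
\begin{proof}
We may assume that $T$ is large. Let $\Delta=d_T(z,z')$ and $\xi=\theta-\theta'$, and take $\sigma$ from Proposition \ref{prop:drift} ($\sigma=0$ if $z=z'$). Let $\mathcal C(s)=\int f\cdot f\circ h_s\,d\mu$, over the fibre of $z$.

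Cut $[0,T]$ into intervals of equal length $B\asymp T^{3/4}$. On each of them $\sigma(t)$ and $\xi t$ are constant up to $O(DT^{-\alpha/4})$, and $P_B(h_tz)\gg T^{1/4}$ by \eqref{Psub}. For $|s|\ll D$ the function $f\cdot f\circ h_s$ has $C^{n_0}$ norm $O(D^{2n_0})$. So (a) and \eqref{equi} give
$$
\av{\Phi_u\overline{\Phi_{u'}}}{T}=\av{\mathcal C(\sigma(t))e(\xi t)}{T}+O(D^CT^{-c}).
$$
The error is $O(1/D)$ if $\alpha_1$ is small.

If $\Delta\geq D^{\alpha/2}$, then \eqref{mix} and (c), with $\eps=\Delta^{-1/2}$, bound the main term by $O(\Delta^{-\kappa_0/2}+\Delta^{-\alpha/2})$. Otherwise $|\xi|=D/T$. Translating $t$ by $T/2D$ then reverses the sign of $e(\xi t)$ and, by (b), changes $\mathcal C(\sigma(t))$ by $O(\Delta D^{-\alpha})$. So the main term is $O(D^{-\alpha/2})$.
\end{proof}

\begin{theorem}\label{thm:LS}
For every $\eps>0$ there is $A_\eps$ with the following property. Let $T,Q\geq1$, and let $\beta$ be a measurable function with $|\beta|\leq1$. Suppose that $\cU\subset\cX\times[0,1]$ is $1$-separated for $D_T$, and that every $u=(z,\theta)\in\cU$ satisfies
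$$
|\av{\beta\Phi_u}{T}|\geq1/Q,\qquad\hgt_T(z)\leq Q .
$$
Then $|\cU|\ll_\eps T^\eps Q^{A_\eps}$.
\end{theorem}
\begin{proof}
Let $\cN(T,Q)$ be the supremum of $\max(1,|\cU|)$ over all such $\beta$ and $\cU$. Volume considerations give
\begin{equation}\label{triv}
\cN(T,Q)\ll(TQ)^C .
\end{equation}
We claim that, for a small fixed $\gamma\in(0,\alpha_1)$,
\begin{equation}\label{rec}
\cN(T,Q)\ll Q^C\cN(T^{1-\gamma},CQ^2).
\end{equation}
Iterating this $O_\eps(1)$ times and finishing with \eqref{triv} proves the theorem. By \eqref{triv}, it suffices to prove \eqref{rec} when $Q\leq cT^\gamma$. In particular $T$ is large.

\emph{Step 1: clusters are small.} Let $\mathcal V\subset\cU$ have $K$ elements and $D_T$-diameter at most $T^{\alpha_1}$. For $L\geq1$, each point of $\mathcal V$ has $O(L^C)$ points of $\mathcal V$ within distance $L$. By Cauchy--Schwarz and Lemma \ref{lem:orth},
$$
K^2Q^{-2}\leq\sum_{u,u'\in\mathcal V}\big|\av{\Phi_u\overline{\Phi_{u'}}}{T}\big|\ll KL^C+K^2L^{-\alpha_1}.
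$$
Taking $L^{\alpha_1}$ to be a large multiple of $Q^2$ gives $K\ll Q^{C}$.

\emph{Step 2: passing to a subinterval.} Let $B=T^{1-\gamma}$. Then $B\leq T/4Q\leq P_T(z)$ for all $(z,\theta)\in\cU$. By Lemma \ref{lem:win} and Fubini's theorem, there are a single $t\in[0,T]$ and a subset $\cU'\subset\cU$ with $|\cU'|\geq|\cU|/8Q$ such that
$$
\big|\av{\beta(t+\cdot)\Phi_{(h_tz,\theta)}}{B}\big|\geq1/4Q,\qquad\hgt_B(h_tz)\leq CQ^2\qquad\text{for }(z,\theta)\in\cU'.
$$
Taking a maximal $1$-separated subset, we cover the points $(h_tz,\theta)$ by at most $\cN(B,CQ^2)$ unit balls for $D_B$. By \eqref{lip}, the elements of $\cU'$ sent to one such ball form a set of $D_T$-diameter $O(T^{C\gamma})$. This is at most $T^{\alpha_1}$ if $\gamma$ is small, so by Step 1 there are $O(Q^C)$ of them. This proves \eqref{rec}.
\end{proof}

\section{PNT for horocycle flows in families - proof of Theorem \ref{thm:A}}
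By Weil's theorems \cite{We1,We2}, the discrete co-compact embeddings of $\Gamma_0$ form a smooth manifold, and $\mathcal T(\Gamma_0)$ is covered by countably many closed coordinate balls $\cW$ that lift to slices transverse to the conjugation orbits. Transversality means exactly that \eqref{cob} has no solution. So we may work with one family of type (II).

Fix a test function $f$ and $\eta\in(0,1)$. Let $\mathcal B_N$ be the set of $z\in\cX$ with $|\sum_{p\leq N}f(h_pz)|\geq\eta\pi(N)$. Let $\beta$ be the indicator function of $\bigcup_{p\leq N}[p-c\eta,p]$. Since $f$ is Lipschitz,
$$
|\av{\beta(t)f(h_tz)}{N}|\gg\eta^2/\log N\qquad\text{for }z\in\mathcal B_N .
$$
By Theorem \ref{thm:LS} with $\theta=0$, the set $\mathcal B_N$ is covered by $O_{\eps,\eta}(N^\eps)$ unit balls for $d_N$, for every $\eps>0$. The projection $\cX\to\cW$ is $G$-invariant and $1$-Lipschitz. Hence the image $\cW_N$ of $\mathcal B_N$ is covered by $O_{\eps,\eta}(N^\eps)$ balls of radius $1/N$.

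Let $N_i=\lceil(1+\eta)^i\rceil$. Since $\sum_iN_i^{\eps-s}<\infty$ for $s>\eps$, the set $\cE(f,\eta)=\limsup_i\cW_{N_i}$ has Hausdorff dimension zero. For large $i$ and $N_i\leq N\leq N_{i+1}$, the averages over $p\leq N$ and over $p\leq N_i$ differ by $O(\eta)$. So for $\omega\notin\cE(f,\eta)$,
$$
\limsup_{N\to\infty}\ \sup_{x\in G/\rho_\omega(\Gamma_0)}\Big|\frac1{\pi(N)}\sum_{p\leq N}f(h_px)\Big|\ll\eta .
$$
Choose a countable set of smooth functions which is dense in $C(\cX)$. Subtract their fibre means and rescale to obtain test functions. The union of the sets $\cE(f,\eta)$, over these $f$ and rational $\eta$, has the required property.\qed

\section{Quantitative results for pairs of horocycle orbits}
From now on we are in case (I), and $f,f_1,f_2$ are test functions.

\subsection{Twisted integrals}
The next bound has no exceptional pairs $(x,y)$.

\begin{proposition}\label{prop:tw}
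There is $\kappa_1>0$ such that, if $1\leq P\leq\min(P_T(x),P_T(y))$ and $|\xi|\geq P^{-\kappa_1}$, then
$$
\av{f_1(h_tx)f_2(h_ty)e(\xi t)}{T}\ll P^{-\kappa_1}.
$$
\end{proposition}
\begin{proof}
Put $B=P^{\kappa_0/6n_0}$ and $Q=P^{\kappa_1}$, where $\kappa_1$ is so small that $Q$ is a small power of $B$. We may assume that $P$ is large and $\xi>0$. For $\xi\geq Q$, integrate by parts. Suppose then that $1/Q\leq\xi\leq Q$ and that the average has modulus at least $1/Q$.

By Lemma \ref{lem:win} there is $E\subset[0,T]$, with $|E|\geq T/8Q$, such that for $t\in E$
\begin{equation}\label{tw1}
\Big|\frac1B\int_0^Bf_1(h_sh_tx)f_2(h_sh_ty)e(\xi s)\,ds\Big|\geq\frac1{4Q},\qquad\hgt_B(h_ty)\ll Q^2 .
\end{equation}
Let $\Sigma$ be the $B^{-3}$-neighbourhood of $\{h_tx:t\in E\}$. Convolution with a bump function on $G$ gives $0\leq\varphi\leq1_\Sigma$ with $\varphi(h_tx)=1$ for $t\in E$ and $\|\varphi\|_{C^{n_0}}\ll B^{3n_0}$. So \eqref{equi} gives $\mu(\Sigma)\gg1/Q$. Since $\mu$ is invariant under $a_\tau$, there is $x_0\in X$ such that $a_\tau x_0\in\Sigma$ for a set of $\tau\in[0,c/Q]$ of measure $\gg Q^{-2}$.

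For each such $\tau$ choose $t\in E$ with $d(h_tx,a_\tau x_0)\leq B^{-3}$, and put $z_\tau=a_{-\tau}h_ty$. For $0\leq s\leq B$,
$$
f_1(h_sh_tx)=f_1(h_{e^{-\tau}s}x_0)+O(\tau+1/B),\qquad f_2(h_sh_ty)=f_2(h_{e^{-\tau}s}z_\tau)+O(\tau).
$$
Put $\beta(s)=f_1(h_sx_0)e(\xi s)$ and $\theta_\tau=\xi(e^\tau-1)\in[0,1]$. If $c$ is small, a change of variable in \eqref{tw1} gives
$$
\big|\av{\beta(s)f_2(h_sz_\tau)e(\theta_\tau s)}{B}\big|\geq1/8Q,\qquad\hgt_B(z_\tau)\ll Q^2 .
$$
The numbers $\theta_\tau$ fill a set of measure $\gg Q^{-3}$, so $\gg BQ^{-3}$ of them are $1/B$-separated. Theorem \ref{thm:LS} with $\eps=1/2$ now gives $BQ^{-3}\ll B^{1/2}Q^C$. This is false if $\kappa_1$ is small enough.
\end{proof}

\subsection{Separated orbits}
In the next two propositions we assume that $z_1,\dots,z_K\in X$ satisfy
\begin{equation}\label{sep}
P_T(z_i)\geq P,\qquad d_T(z_i,z_j)\geq B\quad(i\neq j),\qquad 2\leq B\leq\min(K,P^{1/2}).
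\end{equation}

\begin{proposition}\label{prop:bes}
There is $\kappa_2>0$ such that, if $|\beta|\leq1$, then
$$
\frac1K\sum_{i\leq K}|\av{\beta(t)f(h_tz_i)}{T}|\ll B^{-\kappa_2}.
$$
\end{proposition}
\begin{proof}
We may assume that $B$ is large. We first show that, for $i\neq j$ and $1\leq Y\leq B^{1/2}$, the set
$$
E=\{t\in[0,T]:\ \hgt_B(h_tz_i)\leq Y,\ \ d_B(h_tz_i,h_tz_j)\leq2\}
$$
has measure $O((Y/B)^{1/2}T)$.

Put $R=cB/Y$. For $t\in E$ there is $g$ with $z_j=gz_i$ such that the function $\psi_g(s)=|h_sgh_{-s}|_B$ satisfies $\psi_g(t)\leq C$. Let $I_t$ be the component of $t$ in $\{s\in[0,T]:\psi_g(s)\leq R\}$. If $I_t=[0,T]$, then \eqref{size} gives $|g|_T\ll R$, which contradicts $d_T(z_i,z_j)\geq B$ for small $c$. So $\psi_g$ attains the value $R$ on $I_t$. At every $s\in E\cap I_t$, the uniqueness statement preceding \eqref{conj} gives $\psi_g(s)\leq C$. As $\psi_g$ is a maximum of moduli of quadratic polynomials, $|E\cap I_t|\ll R^{-1/2}|I_t|$. There are finitely many distinct intervals $I_t$, and some subfamily covers $E$ with multiplicity at most two. This proves the bound for $|E|$.

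Now put $Q=B^{\kappa_2}$, and suppose that the average in the proposition is at least $2/Q$. Then at least $K/Q$ of its terms are at least $1/Q$. Let $S_t$ be the set of $i$ with
$$
\big|\av{\beta(t+s)f(h_sh_tz_i)}{B}\big|\geq1/4Q,\qquad\hgt_B(h_tz_i)\leq CQ^2,
$$
where the average is in $s$. By Lemma \ref{lem:win}, $\av{|S_t|}{T}\gg KQ^{-2}$. By Theorem \ref{thm:LS}, the points $h_tz_i$, $i\in S_t$, lie in $O(B^{1/4}Q^C)$ unit balls for $d_B$. So $\gg|S_t|^2B^{-1/4}Q^{-C}$ pairs $(i,j)\in S_t^2$ satisfy $d_B(h_tz_i,h_tz_j)\leq2$. Averaging over $t$ and using the first part with $Y=CQ^2$, we get
$$
K^2B^{-1/4}Q^{-C-4}\ll K+K^2QB^{-1/2}.
$$
Since $K\geq B$, this is false if $\kappa_2$ is small enough.
\end{proof}

\subsection{Estimates for discrete time}
\begin{proposition}\label{prop:disc}
There is $\kappa_3>0$ such that, if $1\leq s\leq P^{\kappa_3}$ and $|\beta_n|\leq1$, then
$$
\frac1K\sum_{i\leq K}\Big|\sum_{n\leq T/s}\beta_nf(h_{sn}z_i)\Big|\ll\frac TsB^{-\kappa_3}.
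$$
If $(\beta_n)$ is supported on the primes, the right side may be divided by $\sqrt{\log T\log P}$.
\end{proposition}
\begin{proof}
Let $W(t)=|\frac1K\sum_i\epsilon_if(h_tz_i)|^2$, where $|\epsilon_i|=1$. Proposition \ref{prop:bes} with $\beta(t)=f(h_tz_j)$ gives $\av WT\ll B^{-\kappa_2}$. We claim that, for all $s\geq1$,
\begin{equation}\label{EM}
\sum_{n\leq T/s}W(sn)=\frac Ts\av WT+O(TP^{-\kappa_1/2}).
\end{equation}
This is trivial for $s>P^{\kappa_1}$. Otherwise, by the Euler--Maclaurin formula the error is
$$
\int_0^T\big(\{t/s\}-\tfrac12\big)W'(t)\,dt+O(1).
$$
Truncate the Fourier series of $\{t/s\}-\frac12$ after $P$ terms, at a cost of $O(TP^{-1/2})$. The function $W'$ is an average of products to which Proposition \ref{prop:tw} applies, because $Uf$ is a multiple of a test function. So the retained terms contribute $O(TP^{-\kappa_1}\log P)$, and \eqref{EM} follows. Cauchy--Schwarz, with a suitable choice of the $\epsilon_i$, gives the first assertion.

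For the second, let $R=P^{\kappa_1/8}$. Selberg's sieve \cite[Chapter 6]{IK} gives weights $\nu(n)=\sum_{l\mid n}\lambda_l\geq0$ with $\nu(p)=1$ for $p>R$, $\sum_l|\lambda_l|\leq R^2$ and $0\leq\sum_l\lambda_l/l\ll1/\log R$. Applying \eqref{EM} with step $sl$,
$$
\sum_{p\leq T/s}W(sp)\leq R+\sum_{n\leq T/s}\nu(n)W(sn)\ll\frac Ts\cdot\frac{B^{-\kappa_2}}{\log P}+TP^{-\kappa_1/4}.
$$
For small $\kappa_3$ this is $O(TB^{-2\kappa_3}/(s\log P))$. Apply Cauchy--Schwarz and $\pi(T/s)\ll T/(s\log T)$.
\end{proof}

\subsection{Type II sums}
\begin{proposition}\label{prop:II}
There are $\delta\in(0,\frac1{10}]$ and $\kappa>0$ with the following property. If $P=P_N(x)\geq2$, $1\leq M\leq P^\delta$ and $|\beta_n|\leq1$, then
$$
\sum_{M\leq m<2M}\Big|\sum_{n\leq N/m}\beta_nf(h_{mn}x)\Big|\ll NM^{-\kappa}.
$$
If $(\beta_n)$ is supported on the primes, the right side may be divided by $\sqrt{\log N\log P}$.
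\end{proposition}
\begin{proof}
We may assume that $M$ is large. Split the range of $m$ into blocks of $K\asymp M^{1/2}$ consecutive integers. For a block with first element $s$, put $z_m=a_{-\log(m/s)}x$. Then $P_N(z_m)\asymp P$ and
$$
f(h_{mn}x)=f(a_{\log(m/s)}h_{sn}z_m)=f(h_{sn}z_m)+O(M^{-1/2}).
$$
We may also replace the range $n\leq N/m$ by $n\leq N/s$. Both errors are acceptable; for the primes we use the Brun--Titchmarsh inequality.

Next, $d(a_\tau y,y)\gg\tau^2$ for all $y\in X$ and small $\tau\neq0$. Indeed, if $a_\tau y=gy$ with $\|g-I\|\leq c\tau^2$, then $g^{-1}a_\tau$ is conjugate to an element of $\Gamma$ with trace in $(2,2+\tau^2)$. This is impossible for small $\tau$, because $\Gamma$ has a shortest closed geodesic. It follows that $d_N(z_m,z_{m'})\gg N/M^2$ for $m\neq m'$ in the same block. So \eqref{sep} holds with $T=N$, $B=K$ and $cP$ in place of $P$. If $\delta$ is small, Proposition \ref{prop:disc} applies to each block and gives the result.
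\end{proof}

\section{The case of a fixed lattice - proofs of Theorems \ref{thm:B} and \ref{thm:C}}
When $P_N(x)$ is small the orbit is close to a periodic one, and we use the following substitute for the estimates above.

\begin{proposition}\label{prop:cusp}
There are $A\geq1$ and $\delta_1\in(0,1)$ with the following property. Suppose that $P=P_N(x)\leq N^{\delta_1}$, and put $Q=\max(P,\log N)$. Then, as $P\to\infty$, uniformly in $x$ and $N$,
\begin{enumerate}
\item[(a)] $\displaystyle\sum_{p\leq N}f(h_px)=o(\pi(N))$;
\item[(b)] $\displaystyle\sum_{\substack{Q^A\leq m\leq N^{1/10}\\ \Omega(m)=k-1}}\ \sum_{q\leq N/m}f(h_{mq}x)=o(\pi_k(N))$ for each fixed $k\geq2$.
\end{enumerate}
\end{proposition}

The proposition is vacuous for co-compact $\Gamma$. We first deduce the theorems from it, and prove it in Section \ref{sec:cusp}. By approximation it is enough to consider test functions.

\begin{proof}[Proof of Theorem \ref{thm:B}]
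Put $L=\log\log N$. Recall that $\pi_k(N)\asymp NL^{k-1}/\log N$, and that $\sum1/m\ll L^j$ when $m\leq N$ runs over the integers with $\Omega(m)=j$.

Fix $0<\gamma\leq\frac1{10}$. Write each $n$ with $\Omega(n)=k$ as $mq$, where $q$ is its largest prime factor. If $m>N^\gamma$, then $n$ has two prime factors exceeding $N^{\gamma/k}$, and there are $O_\gamma(NL^{k-2}/\log N)$ such $n\leq N$. If $m\leq N^\gamma$, dropping the condition that $q$ is the largest factor adds at most $N^{2\gamma}$ terms. Thus
\begin{equation}\label{dec}
\sum_{n\leq N,\ \Omega(n)=k}f(h_nx)=\sum_{\substack{m\leq N^\gamma\\ \Omega(m)=k-1}}\ \sum_{q\leq N/m}f(h_{mq}x)+O_\gamma\Big(\frac{\pi_k(N)}L\Big).
\end{equation}

Let $P=P_N(x)$. If $P>N^{\delta_1}$, take $\gamma=\delta\delta_1$. Summing Proposition \ref{prop:II} over dyadic $M$, we find that the double sum is $O(N/\log N)=O(\pi_k(N)/L)$. This settles the co-compact case, with the stated rate.

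If $P\leq N^{\delta_1}$, take $\gamma=\frac1{10}$ and $A'=\max(A,2/\kappa)$. Since $x$ is not periodic, $P\to\infty$ as $N\to\infty$. The terms with $m\geq Q^A$ are covered by Proposition \ref{prop:cusp}(b). Among the others, those with $(\log N)^{A'}\leq m\leq P^\delta$ contribute $O(N/\log^2N)$ by Proposition \ref{prop:II}. Each remaining $m$ satisfies $m<(\log N)^{A'}$ or $P^\delta<m<P^A$. Its largest prime factor therefore lies in $[2,(\log N)^{A'}]\cup[P^{\delta/k},P^A]$, and the primes in this set have sum of reciprocals $O(\log L)$. So these $m$ contribute $O(NL^{k-2}\log L/\log N)=o(\pi_k(N))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For a test function $f$ and $\eta>0$ let
$$
\cE_N=\Big\{x\in X:\ P_N(x)>N^{\delta_1},\ \ \Big|\sum_{p\leq N}f(h_px)\Big|\geq\eta\pi(N)\Big\}.
$$
Apply Proposition \ref{prop:disc} with $s=1$, $T=N$, $P=N^{\delta_1}$ and $K=B$. It gives an integer $B=B(f,\eta)$ such that, for large $N$,
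\begin{equation}\label{few}
\cE_N\text{ does not contain $B$ points at mutual $d_N$-distances at least $B$.}
\end{equation}
By Proposition \ref{prop:cusp}(a), for a fixed non-periodic $x$ and large $N$, the second condition defining $\cE_N$ implies the first.

(a) By \eqref{few}, $\cE_N$ is covered by $B$ sets of the form $\{gz:|g|_N\leq CB\}$, hence by $O_B(N)$ balls of radius $1/N$ for $d$. Therefore $\limsup_i\cE_{N_i}$ has dimension at most $1$, where $N_i=\lceil(1+c\eta)^i\rceil$. Every non-periodic point at which \eqref{PNT} fails lies in such a set, with $f$ in a fixed countable family and $\eta$ rational.

(b) Take a smooth $\varphi\neq0$ with values in $[0,1]$ and compact support in $O$. Put $\eta=\int\varphi\,d\mu$ and $f=\varphi-\eta$. A non-periodic point whose prime orbit misses $O$ lies in $\cE_N$ for all large $N$. If $d_N(z,z')<B$ for arbitrarily large $N$, then $z'=g_Nz$ with $|g_N|_N\ll B$, and passing to a limit gives $z'=h_tz$ for some $t$. So points on distinct horocycles are at $d_N$-distance at least $B$ for large $N$. By \eqref{few}, fewer than $B$ horocycles can occur. The last assertion follows by letting $O$ run through a countable base.
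\end{proof}

\section{Orbits close to a periodic orbit - proof of Proposition \ref{prop:cusp}}\label{sec:cusp}
\subsection{Character sums along periodic orbits}
Let $y$ be periodic with period $\Pi\geq1$. The function $\theta\mapsto f(h_{\Pi\theta}y)$ is $1$-periodic and has second derivative $O(\Pi^2)$. Its mean is $O(\Pi^{-\kappa_0})$ by \eqref{equi}. Hence, for $J_0\gg\Pi^3$,
\begin{equation}\label{four}
f(h_{\Pi\theta}y)=\sum_{1\leq|j|\leq J_0}c_je(j\theta)+O(\Pi^{-\kappa_0}),\qquad|c_j|\leq1 .
\end{equation}
In this section $\varphi$ denotes Euler's function.

\begin{lemma}\label{lem:char}
There is $\kappa_4>0$ such that, if $y$ has period $\Pi=r/b$ with $(b,r)=1$, then for every Dirichlet character $\chi$ modulo $r$,
$$
S_\chi:=\sum_{u\bmod r}\chi(u)f(h_uy)\ll\varphi(r)\Pi^{-\kappa_4}.
$$
\end{lemma}
\begin{proof}
We may assume that $\Pi$ is large. Suppose first that $r\leq\Pi^{20}$. Apply Proposition \ref{prop:II} to $y$, with $\beta_n=\chi(n)$ and $M=\Pi^\delta$, and let $N\to\infty$. This gives
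$$
\sum_{M\leq m<2M}\frac1{mr}\Big|\sum_{u\bmod r}\chi(u)f(h_{mu}y)\Big|\ll M^{-\kappa}.
$$
For $(m,r)=1$ the inner sum has modulus $|S_\chi|$, and at least $cM/\log M$ primes $m$ in the range do not divide $r$. So $S_\chi\ll rM^{-\kappa}\log M$, which suffices because $r/\varphi(r)\ll\log\Pi$.

If $r>\Pi^{20}$, insert \eqref{four} with $J_0=\Pi^3$. The Gauss sum bound $|\sum_u\chi(u)e(nu/r)|\leq\sqrt{r\,(n,r)}$ gives $S_\chi\ll\Pi^{9/2}r^{1/2}+\varphi(r)\Pi^{-\kappa_0}$, which also suffices.
\end{proof}

\subsection{Approximation by periodic orbits}
As $P<N$, we can write $x=gw$, where $w$ has period $1$ and the first column $(v_1,v_2)$ of $g$ satisfies $v_1^2+N^2v_2^2=P$. Put
$$
\ell(t)=v_1+v_2t,\qquad\phi(t)=\frac{g_{12}+g_{22}t}{\ell(t)},\qquad\text{so that}\quad\phi'(t)=\ell(t)^{-2}.
$$
Fix a small $\eps>0$, and let $\cI$ be the set of $t\in[\eps N,N]$ with $|\ell(t)|\geq\eps\sqrt P$ and $|2v_1-v_2t|\geq\eps\sqrt P$. Its complement in $[0,N]$ consists of $O(1)$ intervals of total length $O(\eps N)$. By the Brun--Titchmarsh inequality, the terms with $p\notin\cI$ in (a) contribute $O(\eps\pi(N))$, and those with $mq\notin\cI$ in (b) contribute $O(\eps\pi_k(N))$. So it suffices to treat times in $\cI$. From now on implied constants may depend on $\eps$. We take $\delta_1$ small and $P$ large, so that $Q\leq N^{\delta_1}$.

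For $\ell_0\neq0$ the point $y_{\ell_0}=\diag(\ell_0,\ell_0^{-1})w$ has period $\ell_0^2$. From
$$
h_tg=\begin{pmatrix}1&0\\v_2/\ell(t)&1\end{pmatrix}\begin{pmatrix}\ell(t)&0\\0&\ell(t)^{-1}\end{pmatrix}h_{\phi(t)}
$$
we obtain, for $t\in\cI$ and $|\ell(t)/\ell_0-1|\leq\frac12$,
\begin{equation}\label{app}
f(h_tx)=f(h_{\ell_0^2\phi(t)}y_{\ell_0})+O\big(1/N+|\ell(t)/\ell_0-1|\big).
\end{equation}

\subsection{Minor arc estimates}
\begin{lemma}\label{lem:minor}
There are absolute constants $A$ and $C_1$ with the following property. Let $J\subset\cI$ be an interval, $1\leq|j|\leq P^3$ and $|\alpha_m|,|\beta_n|\leq1$. Assume that either $Q^A\leq M\leq N^{1/2}$, or $M\leq Q^{2A}$ and $\beta_n\equiv1$. If
$$
\Big|\sum_{M\leq m<2M}\ \sum_{n:\,mn\in J}\alpha_m\beta_ne(j\phi(mn))\Big|\geq NQ^{-40},
$$
then there are coprime integers $b,r$ with
\begin{equation}\label{major}
1\leq r\leq Q^{C_1},\qquad|v_1^{-2}-b/r|\leq Q^{C_1}/N,\qquad|v_2|\leq Q^{C_1}/N^2 .
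\end{equation}
\end{lemma}
\begin{proof}
We use van der Corput's inequality: if $|F''|\asymp\lambda$ on an interval of length $O(K)$, then $\sum e(F(n))\ll K\lambda^{1/2}+\lambda^{-1/2}$ over that interval \cite[Chapter 8]{IK}.

Let $Q^A\leq M\leq N^{1/2}$, with $A\geq300$. Restrict $m$ to a suitable interval of length $MQ^{-200}$ and apply Cauchy--Schwarz in $n$. We find $m_1,m_2$ with $MQ^{-281}\leq|m_1-m_2|\leq MQ^{-200}$ and
$$
\Big|\sum_{n:\,m_1n,\,m_2n\in J}e\big(j\phi(m_1n)-j\phi(m_2n)\big)\Big|\gg\frac NMQ^{-80}.
$$
The second derivative of the phase is $jn^{-2}(\psi(m_1n)-\psi(m_2n))$, where $\psi(t)=t^2\phi''(t)$. On $J$,
$$
|\psi'(t)|=2|v_2|\,t\,|2v_1-v_2t|\,\ell(t)^{-4}\asymp|v_2|NP^{-3/2}.
$$
So the second derivative has size $\lambda=|jv_2|P^{-3/2}M|m_1-m_2|$, and $\lambda\leq Q^{-198}$ because $|v_2|\leq\sqrt P/N$. Van der Corput's inequality forces $\lambda\ll Q^{160}M^2/N^2$. Hence $|v_2|\leq Q^{450}/N^2$.

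It follows that $\phi'(t)=v_1^{-2}+O(Q^{450}/N)$. Cut $J$ into intervals of length at most $NQ^{-500}$. On each of them $j\phi(t)-jv_1^{-2}t$ is constant up to $O(Q^{-47})$. So on one of them the bilinear sum with phase $jv_1^{-2}mn$ is $\gg NQ^{-540}$. By Dirichlet's theorem there is a reduced fraction $b'/r'$ with $r'\leq NQ^{-A}$ and $|jv_1^{-2}-b'/r'|\leq Q^A/r'N$. Vinogradov's estimate \cite[Lemma 13.8]{IK} bounds the same sum by
$$
O\Big(N(\log N)^2\Big(\frac1M+\frac MN+\frac1{r'}+\frac{r'}N\Big)^{1/2}\Big).
$$
With $A=1100$ this forces $r'\leq Q^A$, and \eqref{major} follows.

Now let $M\leq Q^{2A}$ and $\beta_n\equiv1$. For some $m$ the sum over $n$ is at least $NQ^{-O(1)}$. Its phase has second derivative of size $|jv_2|m^2P^{-3/2}\leq Q^{O(1)}/N$, so van der Corput's inequality gives $|v_2|\leq Q^{O(1)}/N^2$. Linearizing as before and summing a geometric series, we find that $jmv_1^{-2}$ is within $Q^{O(1)}/N$ of an integer. This again gives \eqref{major}.
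\end{proof}

Suppose that \eqref{major} has no solution. Cut $\cI$ into $O(Q)$ intervals $J$ of length at most $N/Q$. By \eqref{app} and \eqref{four}, on each of them
$$
f(h_tx)=\sum_{1\leq|j|\leq P^3}c_{j,J}\,e(j\phi(t))+O(P^{-\kappa_0}),\qquad|c_{j,J}|\leq1 .
$$
The error term is acceptable in both (a) and (b). In (b) there remain $O(Q^5)$ sums, each at most $NQ^{-40}$ by Lemma \ref{lem:minor}.

For (a), apply Vaughan's identity \cite[Chapter 13]{IK}, with both cut-offs equal to $Q^A$, to $\sum_{n\in J}\Lambda(n)e(j\phi(n))$. Remove the logarithmic weight in the type I sums by partial summation. In the type II sums discard the terms whose divisor-bounded coefficient exceeds $Q^{20}$; they contribute $O(NQ^{-20}\log^4N)$. After dyadic subdivision, with the smaller variable taken as $m$, every remaining sum is covered by Lemma \ref{lem:minor}. Hence $\sum_{p\in J}e(j\phi(p))\ll NQ^{-10}$, and (a) follows by summing over $j$ and $J$.

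\subsection{Major arcs}
Suppose that \eqref{major} holds. Then $\cI=[\eps N,N]$ and $\Pi=r/b\asymp P$. Let $\ell_0=\pm\sqrt\Pi$ have the sign of $v_1$. On $\cI$ we have
$$
\ell(t)/\ell_0=1+O(Q^{C_1+1}/N),\qquad\Pi\phi'(t)=1+O(Q^{C_1+1}/N).
$$
Cut $\cI$ into intervals $J$ of length $\asymp NQ^{-C_1-2}$. By \eqref{app}, for each $J$ there is a point $y$ of period $\Pi$ with
$$
f(h_tx)=f(h_ty)+O(1/Q)\qquad(t\in J).
$$

Gallagher's theorem \cite[Theorem 7]{Ga} implies that there is $c_0>0$ such that
$$
\sum_{\chi\bmod r}\Big|\sum_{Z<q\leq Z+H}\chi(q)\log q\Big|\ll H\qquad(r\leq Z^{c_0},\ \ Z^{1-c_0}\leq H\leq Z).
$$
Here the principal character and a possible exceptional character each contribute $O(H)$. Let $m\leq N^{1/10}$ be coprime to $r$. The function $u\mapsto f(h_{mu}y)$ on the integers has period $r$, and we expand it in characters on the reduced residues. By Lemma \ref{lem:char} the coefficients are $O(P^{-\kappa_4})$. If $\delta_1$ is small, Gallagher's bound applies to the interval $J/m$ and gives
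$$
\sum_{q:\,mq\in J}f(h_{mq}x)\ll\big(P^{-\kappa_4}+Q^{-1}\big)\frac{|J|}{m\log N}.
$$
Summing over $J$ with $m=1$ proves (a). Summing also over $m$ proves (b), except for those $m$ with $(m,r)>1$. Since $\sum_{p\mid r}1/p\ll\log\log\log N$, these contribute $o(\pi_k(N))$. This proves Proposition \ref{prop:cusp}.\qed

\section{Appendix: Divergence of horocycle orbits in a family of lattices}\label{sec:app}
We prove Proposition \ref{prop:drift} in case (II).

\subsection{The unstable component of a tangent vector}
Identify the tangent space to the fibre at each $z\in\cX$ with $\mathfrak g$, using the action. With the product structure, a tangent vector at $z$ is then a pair $\zeta=(Y,v)\in\mathfrak g\oplus\R^n$. We call $v$ its base component, and call $\zeta$ vertical if $v=0$. The action preserves the fibres, so
$$
g_*\zeta=\big(\Ad(g)Y+\lambda(g,z)v,\ v\big),
$$
where $\lambda(g,z):\R^n\to\mathfrak g$ is linear and depends smoothly on $(g,z)$.

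The eigenvalues of $\Ad(a_s)$ are $e^s,1,e^{-s}$, and $U$ is the first eigenvector. Let $u(\zeta)$, or $u(Y)$, be the coefficient of $U$ in $Y$ in this eigenbasis. Iterating the formula for $g=a_1$ shows that the limit
$$
Z(\zeta)=\lim_{s\to\infty}e^{-s}u((a_s)_*\zeta)=u(\zeta)+\sum_{j\geq0}e^{-j-1}u\big(\lambda(a_1,a_jz)v\big)
$$
exists, that $Z((a_s)_*\zeta)=e^sZ(\zeta)$, and that
\begin{equation}\label{lin}
(a_s)_*\zeta=e^sZ(\zeta)U+O((1+s)|\zeta|)\qquad(s\geq0).
\end{equation}
In particular $a_s$ is $O(e^s)$-Lipschitz for $s\geq0$. The $j$-th term of the series is $O(e^{-j}|v|)$ and has Lipschitz constant $O(e^{Cj}|v|)$ in $z$. So $Z$ is linear in $\zeta$ and H\"older in $z$.

Put $Z_\zeta(b)=Z((h_b)_*\zeta)$. For some $\alpha>0$ and all $b,b'\in[0,1]$,
\begin{equation}\label{hol}
|Z_\zeta(b)|\ll|\zeta|,\qquad|Z_\zeta(b)-Z_\zeta(b')|\ll|\zeta|\,|b-b'|^\alpha .
\end{equation}
The commutation relation gives the self-similarity
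\begin{equation}\label{self}
Z_\zeta(b_0+e^{-s}b)=e^{-s}Z_{\zeta'}(b),\qquad\zeta'=(a_sh_{b_0})_*\zeta .
\end{equation}
If $\zeta$ is vertical and non-zero, then $Z_\zeta(b)=u(\Ad(h_b)Y)$ is a non-zero polynomial.

\subsection{Non-degeneracy}
\begin{lemma}\label{lem:nv}
If $\zeta\neq0$, then $Z_\zeta$ does not vanish identically on $[0,1]$.
\end{lemma}
\begin{proof}
Let $\mathcal Z$ be the set of tangent vectors $\xi$ with $Z_\xi\equiv0$ on $\R$. It is closed, and it is invariant under scalars and under all $a_s$ and $h_b$. It contains no non-zero vertical vector. By compactness, every vector of $\mathcal Z$ therefore has norm at most $C$ times that of its base component.

Suppose that $Z_\zeta\equiv0$ on $[0,1]$, and let $\zeta_s=(a_sh_{1/2})_*\zeta$. By \eqref{self}, $Z_{\zeta_s}$ vanishes on $[-e^s/2,e^s/2]$. So a limit point of $\zeta_s/|\zeta_s|$, as $s\to\infty$, is a unit vector $\xi\in\mathcal Z$. Its base component $v$ is non-zero and is preserved by $G$. Hence the orbit of $\xi$ under the group $\{a_sh_b\}$ is bounded. Since $G=SO(2)\cdot\{a_sh_b\}$, its $G$-orbit is bounded as well.

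Let $(g,\omega)$ represent the foot point of $\xi$. The stabilizer $g\rho_\omega(\Gamma_0)g^{-1}$ acts by affine maps on the tangent vectors at this point with base component $v$, and it has a bounded orbit. So it fixes the centroid of the closed convex hull of that orbit. Represent the fixed vector at $(g,\omega)\in G\times\cW$ as $(gY,v)$ with $Y\in\mathfrak g$. Invariance under $g\rho_\omega(\gamma)g^{-1}$ means that
$$
g\rho_\omega(\gamma)Y=gY\rho_\omega(\gamma)+g\,\partial_v\rho_\omega(\gamma).
$$
This is \eqref{cob}, which was excluded.
\end{proof}

\begin{lemma}\label{lem:sub}
After decreasing $\alpha$, we have $|\{b\in[0,1]:|Z_\zeta(b)|\leq\eps|\zeta|\}|\ll\eps^\alpha$ for all $\zeta\neq0$ and $\eps>0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:nv} and compactness, $\max_{[0,1]}|Z_\zeta|\geq2c|\zeta|$ for all $\zeta$. By \eqref{hol} there is an integer $L\geq2$, independent of $\zeta$, such that $|Z_\zeta|\geq c|\zeta|$ on one of the intervals $[i/L,(i+1)/L]\subset[0,1]$.

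Apply this to the vector $\zeta'$ in \eqref{self}, with $e^s=L^j$, noting that $|\zeta'|\gg L^{-Cj}|\zeta|$. We find that every $L$-adic subinterval of $[0,1]$ of length $L^{-j}$ contains one of length $L^{-j-1}$ on which $|Z_\zeta|\gg L^{-(C+1)j}|\zeta|$. For small $\eps$ and $j\leq c'\log(1/\eps)$, the smaller interval misses the set in question. So this set has measure $O((1-1/L)^{c'\log(1/\eps)})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:drift} in case (II)}
Let $y=a_{-\log T}z$ and $y'=a_{-\log T}z'$. Let $\zeta$ be the initial velocity of the shortest geodesic from $y$ to $y'$, parametrized by $[0,1]$, so that $|\zeta|=\Delta/T$. Define
$$
\sigma(t)=T\,Z_\zeta(t/T).
$$
Parts (b) and (c) follow from \eqref{hol} and Lemma \ref{lem:sub}.

For (a), put $b=t/T$ and let $0\leq s\leq\log T$. By compactness and the chain rule, the first two derivatives of the map $a_sh_b$ are $O(e^{Cs})$. Taylor's formula and \eqref{lin} give
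$$
d\big(a_sh_by',\ h_{e^sZ_\zeta(b)}a_sh_by\big)\ll(1+s)|\zeta|+e^{Cs}|\zeta|^2 .
$$
The map $a_{\log T-s}$ is $O(Te^{-s})$-Lipschitz, and it sends these two points to $h_tz'$ and $h_{t+\sigma(t)}z$. Hence
$$
d(h_tz',h_{t+\sigma(t)}z)\ll\Delta(1+s)e^{-s}+e^{Cs}\Delta^2/T .
$$
Choosing $e^{Cs}=T^{1/2}$ proves (a).\qed

\begin{thebibliography}{99}
\bibitem{Bo} J. Bourgain, \emph{An approach to pointwise ergodic theorems}, Lecture Notes in Math. 1317, Springer, 1988.
\bibitem{BSZ} J. Bourgain, P. Sarnak, T. Ziegler, \emph{Disjointness of M\"obius from horocycle flows}, arXiv:1110.0992.
\bibitem{DM} S. G. Dani, G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).
\bibitem{DS} S. G. Dani, J. Smillie, \emph{Uniform distribution of horocycle orbits for Fuchsian groups}, Duke Math. J. 51 (1984).
\bibitem{DFI} W. Duke, J. Friedlander, H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. 141 (1995).
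\bibitem{FF} L. Flaminio, G. Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. 119 (2003).
\bibitem{FKR} G. Forni, A. Kanigowski, M. Radziwi\l\l, \emph{Horocycle flows at product of two primes}, arXiv:2409.16687.
\bibitem{Fu} H. Furstenberg, \emph{The unique ergodicity of the horocycle flow}, Lecture Notes in Math. 318, Springer, 1973.
\bibitem{Ga} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. 11 (1970).
\bibitem{GT} B. Green, T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012).
\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{KR} A. Kanigowski, M. Radziwi\l\l, \emph{Density of orbits of horocycle flows at sub-quadratic polynomial times}, arXiv:2510.21964.
\bibitem{Ka} A. Katz, \emph{On mixing and sparse ergodic theorems}, arXiv:1612.01146.
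\bibitem{KM} D. Kleinbock, G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. 171 (1996).
\bibitem{LMW} E. Lindenstrauss, A. Mohammadi, Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, Ann. of Math. 204 (2026).
\bibitem{LMY} E. Lindenstrauss, A. Mohammadi, L. Yang, \emph{Polynomially effective equidistribution for unipotent orbits in products of $\mathrm{SL}_2$ factors}, arXiv:2601.09983.
\bibitem{Mc} T. McAdam, \emph{Almost-primes in horospherical flows on the space of lattices}, arXiv:1802.08764.
\bibitem{Ra1} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).
\bibitem{Ra2} M. Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem{SU} P. Sarnak, A. Ubis, \emph{The horocycle flow at prime times}, J. Math. Pures Appl. 103 (2015).
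\bibitem{Sk} L. Streck, \emph{Non-concentration of primes in $\Gamma\backslash PSL_2(\R)$}, preprint, 2023.
\bibitem{St} A. Str\"ombergsson, \emph{On the deviation of ergodic averages for horocycle flows}, J. Mod. Dyn. 7 (2013).
\bibitem{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\bibitem{We1} A. Weil, \emph{On discrete subgroups of Lie groups}, Ann. of Math. 72 (1960).
\bibitem{We2} A. Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. 80 (1964).
\bibitem{Wi} M. Wierdl, \emph{Pointwise ergodic theorem along the prime numbers}, Israel J. Math. 64 (1988).
\end{thebibliography}
\end{document}
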